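\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage{paralist}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pa{\partial}
\def\pt{\partial_t}
\def\om{\omega}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\vt{\vartheta}
\def\re{{\mathrm e}}
\def\vn{{\mathbf n}}
\def\fp{{\mathfrak p}}
\def\fm{{\mathfrak m}}
\def\fe{{\mathfrak e}}
\def\sP{{\mathsf P}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cY{{\mathcal Y}}
\def\tn#1{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dev}{dev}
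\DeclareMathOperator{\dist}{dist}

\title{Nonlinear instability of inviscid Maclaurin spheroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Maclaurin spheroids, free boundary Euler equations, nonlinear instability, negative energy modes, inertial modes, resonance, commutator, uniform estimates}

\begin{document}

\begin{abstract}
We prove that for the free boundary Euler equations of a self-gravitating ideal liquid, the Maclaurin spheroid is nonlinearly unstable for a dense set of eccentricities between the Jacobi point $0.8127$ and Riemann's point $0.9529$, a range in which no normal mode grows. Thus Lyapunov's interval of stability cannot be enlarged, even without viscosity. For each of these eccentricities we construct a solution that departs from the spheroid at the rate $1/|t|$, starting at $t=-\infty$. It is driven by a $1{:}2$ resonance between an inertial mode and the bar mode of negative energy. The estimates rely on a second order operator that commutes with the linearized equations.
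\end{abstract}

\maketitle

\section{\bf Introduction}

This article concerns an isolated body of \emph{ideal} liquid held together by its own gravity. The density and the gravitational constant are set to $1$, and we use a frame rotating about the $x_3$ axis with angular velocity $\om>0$. With the notation $Ju:=(0,0,1)\times u$, the velocity $u$, the pressure $p$ and the liquid region $\Omega(t)\subset\mathbb R^3$ obey
\begin{subequations}\label{Euler}
\begin{gather}
\pt u+u\cdot\nabla u+2\om Ju+\nabla(p+\Psi_\Omega)=0,\qquad \dv u=0\qquad\text{in }\Omega(t),\\
p=0\ \text{ on }\pa\Omega(t),\qquad \pa\Omega(t)\text{ moves with velocity }u,
\end{gather}
\end{subequations}
where the gravitational and centrifugal potentials are combined in
\[
\Psi_\Omega(x):=-\int_\Omega\frac{dx'}{|x-x'|}-\frac{\om^2}{2}(x_1^2+x_2^2).
\]

Let $B$ be the unit ball and $S=\pa B$. For an eccentricity $e\in(0,1)$ put
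\[
c:=\sqrt{1-e^2},\qquad \xi:=c/e,\qquad A:=\operatorname{diag}(1,1,c).
\]
The Maclaurin spheroid is the steady solution
\be\label{Mac}
\Omega=AB,\qquad u=0,\qquad \om^2=2\pi\big(\xi(1+3\xi^2)\operatorname{arccot}\xi-3\xi^2\big).
\ee
Two eccentricities are distinguished in the classical theory \cite{Ch}. The Jacobi ellipsoids branch off at $e_J\approx0.8127$, and below this value Lyapunov \cite{Ly} proved stability, in an integral sense and for as long as the motion exists. Above $e_R\approx0.9529$ there is a growing mode, found by Riemann \cite{Ri}. For $e_J<e<e_R$ the spheroid is a saddle point of the energy, but the Coriolis force keeps all frequencies real, and the spheroid is customarily called dynamically stable. To our knowledge, its stability under the nonlinear equations \eqref{Euler} has not been decided for any $e$ in this range.

We measure the initial disturbance in a strong sense and its effect in a weak sense,
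\[
\dist_{e,k}(\Omega,u):=\inf_\eta\big(\|\eta-Ay\|_{C^k(\bar B)}+\|u\circ\eta\|_{C^k(\bar B)}\big),
\qquad
\dev(\Omega):=\inf_{\Omega'}|\Omega\,\triangle\,\Omega'|.
\]
Here $\eta=\eta(y)$ ranges over diffeomorphisms $\bar B\to\bar\Omega$, and $\Omega'$ ranges over all spheroids with semi-axes at most $2$, in any position. In particular $\dev$ does not detect a drift, a tilt, or a move along the Maclaurin sequence.

\begin{theorem}\label{thm:main}
There is a dense set $\mathfrak D\subset(e_J,e_R)$ such that for every $e\in\mathfrak D$, the equations \eqref{Euler} with $\om$ as in \eqref{Mac} have a classical solution on a time interval $(-\infty,t_0]$, $t_0<0$, which is $C^\infty$ in space and satisfies
\be\label{main:est}
\dist_{e,k}\big(\Omega(t),u(t)\big)\le \frac{C_k}{|t|}\quad\text{for every }k,
\qquad\quad
\dev\big(\Omega(t)\big)\ge\frac1{C|t|}.
\ee
\end{theorem}

Lemma \ref{lem:res} supplies a resonance, Lemma \ref{lem:formal} builds a formal solution on it, and the estimate of Lemma \ref{lem:lin} turns this into an exact solution. Since the solution converges to the spheroid, the two have the same volume, energy and angular momentum.

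\begin{corollary}\label{cor}
\begin{enumerate}[(i)]
\item For $e\in\mathfrak D$ the Maclaurin spheroid is unstable: there is $\delta>0$ such that for all $k$ and $\ep>0$, some solution starts with $\dist_{e,k}<\ep$ and later has $\dev\ge\delta$.
\item Let $\varpi$ be any increasing function with $\varpi(0+)=0$. Consider the set of $e\in(e_J,e_R)$ for which there exist integers $k,C$ such that, for $\ep\le 1/C$, all classical solutions starting with $\dist_{e,k}\le\ep$ satisfy $\dev\le C\varpi(\ep)$ while they exist. This set is meagre.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), start the solution of Theorem \ref{thm:main} at a very negative time and take $\delta=\dev(\Omega(t_0))$. For (ii), view the solution belonging to $e_*\in\mathfrak D$ in the frame rotating with $\om(e)$, the two frames being aligned at time $t$. At that time $\dist_{e,k}\le C_k(|t|^{-1}+|e-e_*|)$, while $\dev(\Omega(t_0))$ is unchanged. So for given $k,C$ the estimate fails in a neighbourhood of each $e_*\in\mathfrak D$, and it can hold only on a nowhere dense set.
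\end{proof}

Thus $(0,e_J)$ is not contained in any longer open interval of stable spheroids. We do not decide whether an individual $e\in(e_J,e_R)\setminus\mathfrak D$ is stable.

The known instabilities of the spheroids in this range require dissipation. That viscosity destabilizes them was predicted by Kelvin and Tait and shown for the linearized problem by Roberts and Stewartson \cite{RS}; see \cite{So} for a rigorous theory and \cite{KV} for the history. Without viscosity, they are nonlinearly \emph{stable} among motions with linear velocity fields \cite{Ri,RO}, so the solution of Theorem \ref{thm:main} cannot be such a motion. Their normal modes were found by Bryan \cite{Br}; see also \cite{BO}. The closest inviscid results concern triaxial Riemann ellipsoids, many of which Lebovitz and Lifschitz \cite{LL} found to be linearly unstable through the elliptical instability \cite{Ke}; see \cite{La} for recent work. Our solution uses the same parametric resonance, together with the reaction of the excited wave on the shape of the body.

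\subsection{Instability without a growing mode}
Two ordinary differential equations show the mechanism and the main analytic difficulty.
\medskip

\noindent{\bf Example 1}. The following is a form of Cherry's example \cite{Che},
\[
\alpha'=-i\nu\alpha+\bar\alpha\beta,\qquad \beta'=-2i\nu\beta+\alpha^2 .
\]
The origin is linearly stable, but the conserved energy $|\alpha|^2-|\beta|^2$ is indefinite, and $(\alpha,\beta)=|t|^{-1}(\re^{-i\nu t},\re^{-2i\nu t})$ is a solution for $t<0$. In finite dimensions, higher order terms are handled by series in $|t|^{-1}$ and $\log|t|$, see \cite{KF}. We use series of the same type. In our problem infinitely many other modes could join the resonance, and they have to be excluded.\hfill$\square$
\medskip

\noindent{\bf Example 2}. The equation $w''=w/|t|$ has solutions of size $|t|^{1/4}\re^{\pm2\sqrt{|t|}}$. Thus a perturbation of size $1/|t|$ can turn linear growth into growth faster than every power of $|t|$, whereas a formal series is only accurate to every power of $|t|$.\hfill$\square$
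\medskip

We therefore need norms of all orders in which the linearized flow is \emph{bounded}. The usual Sobolev energy estimates give only exponential bounds. Instead we measure derivatives by powers of a second order operator commuting with the linear part, a technique used by Cheng and Schochet \cite{CS} for rotating shallow water. Our operator is the Legendre operator, which Colin de Verdi\`ere and Vidal \cite{CV} showed to commute with the inertial wave operator of a rigid ellipsoid. Linear growth also arises from a drift of the centre of mass. We remove it by considering only solutions that are symmetric under $x\mapsto-x$.

Section \ref{sec:modes} treats the commuting operator and the normal modes. In section \ref{sec:res} we find the resonant eccentricities, and in section \ref{sec:formal} we construct a formal solution. Section \ref{sec:est} contains the uniform estimates and the proof of Theorem \ref{thm:main}. Elementary facts on the Newtonian potential, which are used throughout, are proved in section \ref{sec:pot}.

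\section{\bf Commuting operator and normal modes}\label{sec:modes}

The dot product is extended bilinearly to complex vectors, and $\vn:=(1,i,0)$. A function or field has \emph{azimuthal number} $m$ if its cylindrical components are proportional to $\re^{im\varphi}$. The letter $d$ denotes a loss of derivatives that may increase from line to line but does not depend on the index $s$.

\subsection{The Legendre operator}\label{sub:leg}
Let $\cV_n$ be the space of polynomials of degree at most $n$ that are orthogonal in $L^2(B)$ to all polynomials of degree less than $n$. Let $\cY_\ell$ be the spherical harmonics of degree $\ell$ on $S$. The operator
\[
L:=-\Delta+(y\cdot\nabla)(y\cdot\nabla+3)+\tfrac94
\]
equals $(n+\frac32)^2$ on $\cV_n$, see \cite{CV,DX}. We write $\Lambda$ both for $L^{1/2}$, acting componentwise on fields in $B$, and for $(-\Delta_S+\frac14)^{1/2}$ on $S$. Thus $\Lambda=\ell+\frac12$ on $\cV_{\ell-1}$ and on $\cY_\ell$. Put
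\[
\|f\|_s:=\|\Lambda^sf\|_{L^2(B)},\qquad |h|_s:=\|\Lambda^sh\|_{L^2(S)}.
\]

\begin{lemma}\label{lem:comm}
If $v\in C^\infty(\bar B)^3$ is divergence-free, then so is its component in $\cV_{\ell-1}^3$, and the normal trace of that component lies in $\cY_\ell$. Hence $\dv\Lambda^sv=0$, and $(\Lambda^sv)\cdot y=\Lambda^s(v\cdot y)$ on $S$.
\end{lemma}

\begin{proof}
We have $\dv L=\big(-\Delta+(y\cdot\nabla+1)(y\cdot\nabla+4)+\frac94\big)\dv$. So $L$ and its spectral projections preserve divergence-free polynomial fields. These are dense among smooth divergence-free fields, as one sees by approximating a vector potential. If $v\in\cV_{\ell-1}^3$ is divergence-free, then $v\cdot y$ has degree at most $\ell$, and $\int_Sf\,v\cdot y=\int_Bv\cdot\nabla f=0$ whenever $\deg f<\ell$.
\end{proof}

The coordinate projection $\mathbb S^4\to\bar B$ carries surface measure to a multiple of Lebesgue measure, and it pulls $\cV_n$ back to spherical harmonics of degree $n$ (cf.\ \cite{DX}). So $\|\cdot\|_s$ is a Sobolev norm on a closed manifold. The usual interpolation, product and composition estimates follow, and for integers $s\ge1$,
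\be\label{KP}
\|[\Lambda^s,g]f\|_0\le C_s\big(\|g\|_d\|f\|_{s-1}+\|g\|_{s+d}\|f\|_0\big).
\ee
By Markov's inequality, $\|f\|_{C^k}\le C_k(n+1)^{2k+2}\|f\|_0$ on $\cV_n$. Thus the norms $\|\cdot\|_s$ define the topology of $C^\infty(\bar B)$. Moreover, a linear map that is bounded from $C^1$ to $L^2$ and raises the degree of polynomials by at most one loses at most $d$ derivatives. This covers $\pa_{y_i}$, restriction to $S$, the harmonic extension $\mathsf H$ from $S$ to $B$, and the radial integrals $f\mapsto y_i\int_0^1f(ry)r^k\,dr$.

\subsection{Normal modes}
Write $x=Ay$, $u=Av$, $G_0=A^2$ and $\Pi=p+\Psi_\Omega$. Describe the boundary by $y=\varrho(t,\theta)\theta$, $\theta\in S$, where $\varrho=(1+3h)^{1/3}$. The volume is that of the spheroid exactly when $\int_Sh=0$. Then \eqref{Euler} reads
\be\label{Eul:y}
\begin{gathered}
G_0(\pt v+v\cdot\nabla v)+2\om Jv+\nabla\Pi=0,\qquad\dv v=0,\\
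\pt h=\varrho^2v\cdot\theta-\varrho\,v\cdot\nabla_S\varrho\quad\text{and}\quad\Pi=\Psi_\Omega\qquad\text{at }y=\varrho\theta .
\end{gathered}
\ee
We write the linearization at the spheroid as $\pt U=\cL U$ with $U=(v,h)$. It is
\be\label{lin0}
G_0\pt v+2\om Jv+\nabla q=0,\quad\dv v=0\ \text{ in }B,\qquad \pt h=v\cdot y,\quad q=K_0h\ \text{ on }S,
\ee
where
\[
K_0h(y):=a_0h(y)-c\int_S\frac{h(y')\,dS'}{|A(y-y')|},\qquad a_0:=\pa_r\big(\Psi_{AB}(Ay)\big)\big|_S .
\]
By Lemma \ref{lem:k}, $a_0$ is a positive constant and $K_0$ multiplies the spherical harmonic $Y_\ell^m$ by a number $k_{\ell m}$. The points $e_J$ and $e_R$ are the roots of $k_{22}=0$ and of $\om^2+2k_{22}=0$ respectively \cite{Ch}, and
\be\label{range}
-\tfrac12\om^2<k_{22}<0\qquad\text{for }e_J<e<e_R .
\ee
From now on $e$ lies in this range.

Let $\cP$ be the space of pairs $(v,h)$ in which $v$ is an odd, divergence-free polynomial field and $h$ is an even polynomial on $S$ with mean zero. It is the direct sum of the finite-dimensional spaces $\cP_{\ell m}$, with $\ell=2,4,\dots$ and $|m|\le\ell$, of pairs in $\cV_{\ell-1}^3\times\cY_\ell$ with azimuthal number $m$. Testing \eqref{lin0} with divergence-free fields and using Lemma \ref{lem:comm}, we see that $\cL$ preserves each $\cP_{\ell m}$ and is skew for the Hermitian form
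\[
\cE(U,U'):=\int_BG_0v\cdot\bar v'+\int_S(K_0h)\,\bar h' .
\]

Put $E:=e^2$. For $1\le m\le\ell$, let $\Theta=P_\ell^{(m)}$ be the $m$-th derivative of the Legendre polynomial, with zeros $\mu_1,\dots,\mu_{\ell-m}$. Define
\be\label{Phi}
\begin{aligned}
\Phi_{\ell m}(E,\sigma)&:=\frac m{\sigma(1+\sigma)}+\sum_{i=1}^{\ell-m}\frac1{(1-E+E\mu_i^2)\sigma^2-\mu_i^2}\\
&\phantom{:}=\frac m{\sigma(1+\sigma)}+\frac{\mu\Theta'(\mu)}{c^2\sigma^2\Theta(\mu)},
\qquad\text{where}\quad\mu:=\sigma\sqrt{\frac{1-E}{1-E\sigma^2}} .
\end{aligned}
\ee
Part (ii) of the next lemma is Bryan's dispersion relation \cite{Br}.

\begin{lemma}\label{lem:modes}
\begin{enumerate}[(i)]
\item On each $\cP_{\ell m}$, the operator $\cL$ is diagonalizable with imaginary spectrum. If $m=0$ and $\cL U=0$, then $v$ is purely azimuthal.
\item Let $m\ge1$ and $\sigma\in\mathbb R\setminus\{0,\pm1\}$. Then $-2i\om\sigma$ is an eigenvalue of $\cL$ on $\cP_{\ell m}$ if and only if
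\be\label{disp}
k_{\ell m}\,\Phi_{\ell m}(E,\sigma)=4\om^2 .
\ee
Such an eigenvalue is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem:k}, $\cE$ is positive on $\cP_{\ell m}$ unless $(\ell,|m|)$ is $(2,2)$, $(4,4)$ or $(2,0)$, so only these cases need attention. On $\cP_{\ell\ell}$, the components $v$ and $h$ are multiples of $\nabla(\vn\cdot y)^\ell$ and $(\vn\cdot y)^\ell$, and the eigenvalues are $i\om\pm i\sqrt{\om^2+\ell k_{\ell\ell}}$. On $\cP_{20}$ write $v=\alpha(y_1,y_2,-2y_3)+\beta Jy$ and $h=\gamma(y_1^2+y_2^2-2y_3^2)$. Then
\[
(1+2c^2)\alpha'=2\om\beta-6k_{20}\gamma,\qquad\beta'=-2\om\alpha,\qquad\gamma'=\alpha,
\]
with eigenvalues $0$ and $\pm i\sqrt{(4\om^2+6k_{20})/(1+2c^2)}$. All the radicands are positive by \eqref{range} and Lemma \ref{lem:k}.

If $m=0$ and $\cL U=0$, then $2\om Jv=-\nabla q$, so the horizontal part of $v$ is azimuthal. Hence $\pa_3v_3=0$, and $v\cdot y=0$ on $S$ gives $v_3=0$.

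(ii) For an eigenfunction, the first equation of \eqref{lin0} expresses $v$ as an invertible constant matrix times $\nabla q$. Thus $\nabla q\in\cV_{\ell-1}^3$. The equations $\dv v=0$ and $\pt h=v\cdot y$ become
\be\label{Poinc}
(\pa_1^2+\pa_2^2)q=(\mu^{-2}-1)\pa_3^2q,\qquad
4\om^2\sigma(1-\sigma^2)h=mq-\sigma\mathcal Dq,
\ee
where $\mathcal D:=y_1\pa_1+y_2\pa_2-(\mu^{-2}-1)y_3\pa_3$. The first of these determines the top degree part of $q$ up to a factor, and then $\nabla q\in\cV_{\ell-1}^3$ determines $q$. A solution is
\be\label{Bryan}
q=\int_0^{2\pi}P_\ell(y\cdot\theta_\psi)\,\re^{im\psi}d\psi,\qquad
\theta_\psi=\big(\sqrt{1-\mu^2}\cos\psi,\sqrt{1-\mu^2}\sin\psi,\mu\big),
\ee
because $P_\ell'(y\cdot\theta_\psi)$ is an eigenfunction of $L$. It satisfies $\mathcal Dq=-(\mu^{-1}-\mu)\pa_\mu q$. By the addition theorem, $q|_S$ is a fixed nonzero multiple of $(1-\mu^2)^{m/2}\Theta(\mu)Y_\ell^m$. So if $\Theta(\mu)\neq0$, then \eqref{Poinc} gives $4\om^2h=\Phi_{\ell m}q$ on $S$, and the remaining condition $q=k_{\ell m}h$ is \eqref{disp}.

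If $\Theta(\mu)=0$, then $m<\ell$, $q|_S=0$ and $h\ne0$. This does not give an eigenfunction, since $k_{\ell m}>0$. Finally, $q$ divided by $(1-\mu^2)^{m/2}\mu^{\ell-m}$ is a polynomial in $\mu^{-2}$, in which $(\vn\cdot y)^my_3^{\ell-m}$ has a constant nonzero coefficient. So the case $E\sigma^2=1$ follows by continuity.
\end{proof}

\section{\bf Resonant eccentricities}\label{sec:res}

By \eqref{range}, we can define $\la=\la(e)\in(-\frac14,0)$ and $\nu$ by
\be\label{def:la}
k_{22}=4\la(1+2\la)\,\om^2,\qquad\nu:=2\om\la .
\ee
This is \eqref{disp} for $(\ell,m)=(2,2)$ and $\sigma=2\la$. The corresponding \emph{bar mode} is
\[
b:=(-2i\nu W_b,\;W_b\cdot y),\qquad W_b:=(\vn\cdot y)\vn,\qquad \cL b=-2i\nu b .
\]
Since $|W_b\cdot y|_0^2=2\|W_b\|_0^2$, its energy is negative:
\be\label{neg}
\cE(b,b)=8\om^2\la(1+4\la)\|W_b\|_0^2<0 .
\ee
We call a pair $(\ell,m)$, with $\ell$ even and $1\le m\le\ell$, \emph{resonant} if $-im\nu$ is an eigenvalue of $\cL$ on $\cP_{\ell m}$. Resonant modes are the ones whose pattern rotates together with the bar.

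\begin{lemma}\label{lem:res}
Let $\cI\subset(e_J,e_R)$ be a compact interval with nonempty interior. Let $\fp$ be a sufficiently large prime and $\ell_0:=\fp+1$. Then there is $e\in\cI$ at which the resonant pairs are exactly $(\ell_0,1)$ and $(2,2)$.
\end{lemma}

\begin{proof}
With $\sigma=\la(e)$, the number $\mu\in(-1,0)$ in \eqref{Phi} is analytic in $e$ and tends to $0$ as $e\to e_J$. So it is strictly monotone on a subinterval of $\cI$. For large $\ell_0$, the image of this subinterval contains two consecutive zeros of $P_{\ell_0}'$. Between them $\Phi_{\ell_01}$ passes from one of $\pm\infty$ to the other, while $4\om^2/k_{\ell_01}$ is continuous. Hence $(\ell_0,1)$ is resonant at some $e\in\cI$. We fix this $e$ and exclude all other pairs.

\emph{Transcendence.} Put $X:=-\xi^2=1-1/E$ and $T:=\xi^{-1}\operatorname{arccot}\xi$. By Lemma \ref{lem:k},
\be\label{kI}
\om^2=-4\pi X\,I(N_*),\qquad k_{\ell m}=-4\pi X\,I(z-N_{\ell m}),\qquad I(N):=\int_0^1\frac{N(\mu^2)}{\mu^2-X}\,d\mu .
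\ee
Here $N_*(z)=\frac12(1-3z)$, and $N_{\ell m}\in\mathbb Q[z]$ has degree $\ell$ and satisfies $\int_0^1N_{\ell m}(\mu^2)d\mu=\frac1{2\ell+1}$. In particular $N_{22}=\frac38(1-z)^2$. Polynomial division gives $I(N)=N(X)T+N^\flat(X)$ with $N^\flat\in\mathbb Q[X]$. For $N=N_*$ and $N=z-N_{22}$, the vectors $(N(X),N^\flat(X))$ are
\[
\tfrac12(1-3X,\,-3)\qquad\text{and}\qquad\tfrac18(-3+14X-3X^2,\;13-3X),
\]
and their determinant is $\frac14$. By \eqref{def:la} it follows that $T\in\mathbb Q(X,\la)$, and that every $k_{\ell m}/\om^2$ is a polynomial in $X,\la$ over $\mathbb Q$ of degree at most two in $\la$.

The function $\Phi_{\ell_01}(E,\cdot)$ has more than two poles. So \eqref{disp} for $(\ell_0,1)$ is a nontrivial equation for $\la$, and $\la$ is algebraic over $\overline{\mathbb Q}(E)$. If $E$ were algebraic, then both $\xi$ and $\operatorname{arccot}\xi=\xi T\neq0$ would be algebraic, contrary to Lindemann's theorem. Thus $E$ is transcendental.

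We may therefore embed $\overline{\mathbb Q}(E,\la)$ in the field of Puiseux series over $\overline{\mathbb Q}$ in an indeterminate $E$. The relations \eqref{disp} and \eqref{def:la} are preserved. In the rest of the proof all quantities are such series, and limits and $O$-symbols refer to $E\to0$. Let $T_0:=-\sum_{i\ge0}X^{-i-1}/(2i+1)$ and $\delta:=X(T-T_0)$. Expanding $(\mu^2-X)^{-1}$ in powers of $1/X$ gives
\[
-X\big(N(X)T_0+N^\flat(X)\big)=\int_0^1N(\mu^2)\,d\mu+O(E).
\]
Hence, with $n_{\ell m}\ne0$ denoting the leading coefficient of $N_{\ell m}$,
\be\label{Puis}
\frac{\om^2}{4\pi}=O(E)+\frac{3X-1}2\,\delta,\qquad
\frac{k_{\ell m}}{4\pi}=\frac13-\frac1{2\ell+1}+O(E)+n_{\ell m}X^\ell\delta\,(1+O(E)).
\ee

\emph{Case 1: $\la$ has a finite limit $\la_0$.} Then \eqref{def:la} and \eqref{Puis} give $X^2\delta\to-\frac{16}{45}$. So $\om^2=O(E)$, and $\om^2/k_{\ell m}=O(E^3)$ for $\ell\ge4$. Also $z-N_{21}=-zN_*$, whence $\om^2/k_{21}=-1/X=O(E)$. If $(\ell,m)\ne(2,2)$ satisfies \eqref{disp} with $\sigma=m\la$, we multiply $\Phi_{\ell m}$ by $\sigma(1+\sigma)\Theta(\mu)$, let $E\to0$, and find
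\be\label{root}
f_{\ell m}(m\la_0)=0,\qquad f_{\ell m}(\sigma):=m\Theta(\sigma)+(1+\sigma)\Theta'(\sigma).
\ee

The polynomial $f_{\ell_01}$ has degree $\fp$, and we show that it is irreducible by the argument used in \cite{Ho} for Legendre polynomials. The formula $2^\ell P_\ell(\sigma)=\sum_i(-1)^i\binom\ell i\binom{2\ell-2i}\ell\sigma^{\ell-2i}$ shows that $2^{\ell_0}P_{\ell_0}\equiv4\sigma^{\fp+1}$ modulo $\fp$. Thus $2^{\ell_0}f_{\ell_01}\equiv4\sigma^\fp$. The constant term of $2^{\ell_0}f_{\ell_01}$ is $\pm\ell_0(\ell_0+1)\binom{\ell_0}{\ell_0/2}$, which is not divisible by $\fp^2$. By Eisenstein's criterion, $\la_0$ has degree $\fp$ over $\mathbb Q$.

In particular $\la\notin\mathbb Q$, so Lemma \ref{lem:modes}(ii) applies to every resonant pair $(\ell,m)\ne(2,2)$. By \eqref{root}, such a pair has $\ell-m\ge\fp$. Also $\Theta(m\la_0)\ne0$, because the zeros of $\Theta$ are simple. Thus $H:=c^2\sigma^2\Phi_{\ell m}$ is analytic near $(E,\sigma)=(0,m\la_0)$, and $H(E,m\la)=O(E^3)$. Now
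\[
(1-\mu^2)\Theta''-2(m+1)\mu\Theta'+(\ell-m)(\ell+m+1)\Theta=0 .
\]
Together with \eqref{root}, this gives at the point $(0,m\la_0)$
\[
\pa_\sigma H=-\frac{\ell(\ell+1)\sigma}{1-\sigma^2}\ne0,\qquad \pa_EH=\frac\sigma2\big(\ell(\ell+1)\sigma-m\big).
\]
By the implicit function theorem,
\[
\la=\la_0+\tfrac12(1-m^2\la_0^2)\Big(\la_0-\frac1{\ell(\ell+1)}\Big)E+O(E^2).
\]
The same formula holds for $(\ell_0,1)$. The two coefficients of $E$ are rational cubic polynomials evaluated at a number of degree $\fp>3$. So these polynomials coincide, and $(\ell,m)=(\ell_0,1)$.

\emph{Case 2: $\la\to\infty$.} Again $\la\notin\mathbb Q$, so \eqref{disp} holds for all resonant pairs. Since $\sigma^2\Phi_{\ell m}\to\ell$, they satisfy $k_{\ell m}/k_{22}\to m^2/(2\ell)$. For $(\ell_0,1)$ this forces $X^{\ell_0}\delta$ to be bounded, by \eqref{Puis}. Then $k_{22}/4\pi\to\frac2{15}$, and for every resonant pair
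\[
n_{\ell m}X^\ell\delta\longrightarrow\frac{g_{\ell m}}{15\ell(2\ell+1)},\qquad g_{\ell m}:=m^2(2\ell+1)-10\ell(\ell-1).
\]
As $g_{\ell_01}\ne0$, the limit of $X^{\ell_0}\delta$ is nonzero, which rules out $\ell>\ell_0$. If $\ell<\ell_0$, then $g_{\ell m}=0$. Since $4\ell(\ell-1)\equiv3$ modulo $2\ell+1$, it follows that $2\ell+1$ divides $15$. For even $\ell$ this leaves only $(2,2)$.

Finally let $\ell=\ell_0$ and $m\ge2$. For fixed $\ell$, the number $n_{\ell m}$ is proportional to $(-1)^m\binom{2\ell}{\ell+m}$, so
\[
\binom{2\fp+2}{\fp+1+m}\,|g_{\ell_01}|=\binom{2\fp+2}{\fp+2}\,|g_{\ell_0m}| .
\]
If $m\le\fp-2$, then by Lucas' theorem $\fp$ divides the left side, while the right side is $\pm6m^2$ modulo $\fp$. If $m\ge\fp-1$ and $\fp\ge13$, then both factors on the right exceed those on the left. Either way we have a contradiction.
\end{proof}

We fix such $\ell_0$ and $e$, and an eigenvector
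\[
a=(-i\nu W_a,\;W_a\cdot y)\in\cP_{\ell_01},\qquad\cL a=-i\nu a .
\]
This is an inertial mode, and $\cE(a,a)>0$ because $k_{\ell_01}>0$.

\section{\bf The formal solution}\label{sec:formal}

\subsection{Lagrangian form}
For an embedding $\eta$ of $\bar B$, let $\Psi[\eta]:=\Psi_{\eta(B)}\circ\eta$. In terms of the flow map $\eta(t,y)$, and with $\Pi$ regarded as a function of the label $y$, the equations \eqref{Euler} are
\be\label{Lag}
R:=\pt^2\eta+2\om J\pt\eta+D\eta^{-T}\nabla\Pi=0,\qquad j:=c^{-1}\det D\eta=1,\qquad\Pi=\Psi[\eta]\ \text{ on }S .
\ee
We linearize at any pair $(\eta,\Pi)$ satisfying the boundary condition. As in \cite{Li}, write the variations as $\delta\eta=D\eta\,W$ and $\delta\Pi=q+W\cdot\nabla\Pi$. Direct differentiation gives
\be\label{var}
\begin{gathered}
\delta R=D\eta\,\pt^2W+2(\pt D\eta+\om JD\eta)\pt W+D\eta^{-T}\nabla q+W\cdot\nabla R,\\
\delta j=\dv(jW),\qquad\quad\delta(\Pi-\Psi[\eta])=q-K(jW\cdot y)\ \text{ on }S,
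\end{gathered}
\ee
where $K$ is the symmetric operator
\be\label{def:K}
Kh(y):=j^{-1}\pa_r\big(\Psi[\eta]-\Pi\big)\,h(y)-c\int_S\frac{h(y')\,dS'}{|\eta(y)-\eta(y')|}.
\ee
For the last identity in \eqref{var}, note that $\delta\Psi[\eta]$ is $W\cdot\nabla\Psi[\eta]$ plus the potential of the mass $cjW\cdot y\,dS$ added at the boundary, and that $\nabla(\Psi[\eta]-\Pi)$ is normal to $S$. At the spheroid, $K=K_0$.

\subsection{The resonant system}
Expand \eqref{Eul:y} in powers of $U\in\cP$. By Lemma \ref{lem:pot}(ii), applied to $\eta=\varrho Ay$ with $h$ extended as a polynomial, the Taylor coefficients of the boundary value of $\Psi_\Omega$ are polynomials. So each Taylor coefficient of $\Pi$ solves a Dirichlet problem in $B$ for $\dv G_0^{-1}\nabla$ with polynomial data. The solution is a polynomial, because $f\mapsto\dv G_0^{-1}\nabla((1-|y|^2)f)$ is injective and does not raise the degree. Thus \eqref{Eul:y} defines a formal differential equation on $\cP$,
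\be\label{formal}
\pt U=\cL U+Q(U,U)+\cdots ,
\ee
with $Q$ bilinear and symmetric. It commutes with rotations about the vertical axis. It is reversed by the involution
\[
\mathcal R(v,h)(y):=\big(-\Sigma v(\Sigma y),\,h(\Sigma y)\big),\qquad\Sigma:=\operatorname{diag}(1,-1,1).
\]
The energy
\[
\mathcal H:=\frac12\int_\Omega\big(|u|^2-\om^2(x_1^2+x_2^2)\big)-\frac12\int_\Omega\!\int_\Omega\frac{dx\,dx'}{|x-x'|}
=\text{const}+\frac c2\,\cE(U,U)+\mathcal H_3(U)+\cdots
\]
is conserved order by order, since its rate of change is the integral of $\Psi_\Omega-\Pi$ times the normal velocity over $\pa\Omega$.

Let $\cB:=\cL+im\nu$ on $\cP_{\ell m}$. By Lemma \ref{lem:modes}(i), $\cP=\ker\cB\oplus\operatorname{ran}\cB$, and the sum is $\cE$-orthogonal. Let $\sP$ be the projection onto $\ker\cB$. By Lemma \ref{lem:res},
\[
\ker\cB=\operatorname{span}\{a,\bar a,b,\bar b\}\oplus\mathcal Z,
\]
where $\mathcal Z$ consists of the axisymmetric elements of $\ker\cL$. By Lemma \ref{lem:modes}(i), $\mathcal R$ is the identity on $\mathcal Z$. Further, $\mathcal R$ anticommutes with $\cB$, so it commutes with $\sP$ and interchanges the lines spanned by $a$ and $\bar a$. Hence $\mathcal RQ(a,\bar a)=-Q(a,\bar a)$, and the same holds for $b$. It follows that
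\be\label{Green}
\sP Q(a,\bar a)=\sP Q(b,\bar b)=0,
\ee
an analogue of Greenspan's theorem \cite{Gr} for rigid containers. Comparing azimuthal numbers, we can define $\kappa_1,\kappa_2$ by
\[
2\sP Q(\bar a,b)=\kappa_1a,\qquad\sP Q(a,a)=\kappa_2b .
\]
For $V=2\operatorname{Re}(\alpha a+\beta b)$ we then have
\be\label{PQ}
\sP Q(V,V)=2\operatorname{Re}\big(\kappa_1\bar\alpha\beta\,a+\kappa_2\alpha^2\,b\big).
\ee

\begin{lemma}\label{lem:coupling}
If $\ell_0$ is large enough, depending only on $\cI$, then $\kappa_1\kappa_2>0$.
\end{lemma}

\begin{proof}
Conservation of $\mathcal H$ at cubic order says that $c\,\cE(Q(V,V),V)+D\mathcal H_3(V)\cL V=0$. The second term vanishes, since $\cL V$ is an infinitesimal rotation of $V$. As $\alpha,\beta$ are arbitrary, \eqref{PQ} gives $\kappa_1\cE(a,a)+\bar\kappa_2\cE(b,b)=0$. In view of \eqref{neg}, it suffices to show that $\kappa_1\ne0$.

Suppose $\kappa_1=0$. Then $\cB U'=-2Q(\bar a,b)$ has a solution $U'$ of azimuthal number $1$. Introduce formal quantities $\ep_1,\ep_2$ with
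\[
\ep_1^2=\ep_2^2=0,\qquad \pt\ep_1=-2i\nu\ep_1,\qquad \pt\ep_2=i\nu\ep_2 .
\]
Then $\ep_1b+\ep_2\bar a+\ep_1\ep_2U'$ solves \eqref{formal}. Since $\pt$ is invertible on the span of $\ep_1,\ep_2,\ep_1\ep_2$, the flow of this solution can be found by integration. It has the form $\eta=A(y+\ep_1W_b+\ep_2\bar W_a+\ep_1\ep_2W')$, and it satisfies \eqref{Lag} by the verification given in the proof of Lemma \ref{lem:formal}.

The terms containing $\ep_2$ solve the equations linearized at $\eta_b:=A(y+\ep_1W_b)$. We have $G:=D\eta_b^TD\eta_b=G_0+2\ep_1\vn\vn^T$, and $\vn\vn^T$ anticommutes with $J$. So \eqref{var} becomes
\[
\pt(G\pt W)+2\om J\pt W+\nabla q=0,\qquad\dv W=0,\qquad q=K(W\cdot y)\ \text{ on }S,
\]
for a field $W=\ep_2(\bar W_a+\ep_1W_1)$. The potential inside an ellipsoid is quadratic, so for the motion $\eta_b$ the function $\Psi[\eta_b]-\Pi$ is a quadratic polynomial vanishing on $S$. Its $\ep_1$ coefficient has azimuthal number $2$, and is therefore zero. Hence $K=K_0+\ep_1K_1$, where $K_1$ has the kernel $c\,(\vn\cdot(y-y'))^2|A(y-y')|^{-3}$. With $h_a:=W_a\cdot y$, the $\ep_1\ep_2$ terms give
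\[
-\nu^2G_0W_1-2i\om\nu JW_1+\nabla q_1+2\nu^2(\vn\cdot\bar W_a)\vn=0,\qquad q_1=K_0(W_1\cdot y)+K_1\bar h_a\ \text{ on }S .
\]
Multiply by $\bar W_a$ and integrate. The terms with $W_1$ cancel because $a$ is an eigenvector, leaving
\be\label{solv}
2\nu^2\int_B(\vn\cdot\bar W_a)^2+\int_S\bar h_a\,K_1\bar h_a=0 .
\ee

By \eqref{Bryan}, we can normalize $a$ so that its function $q$ is $q_a=F(r,y_3)\re^{i\varphi}$ in cylindrical coordinates, with $F$ real. From \eqref{lin0},
\[
\nu(\nu+2\om)\,\bar\vn\cdot W_a=\bar\vn\cdot\nabla q_a=r^{-1}\pa_r(rF),
\]
which is real. The Cauchy--Schwarz inequality gives $F(\rho,y_3)^2\le\frac12\int_0^\rho(r^{-1}\pa_r(rF))^2r\,dr$. Taking $\rho=\sqrt{1-y_3^2}$ and integrating in $y_3$, we get $\int_B(\bar\vn\cdot\nabla q_a)^2\ge2|q_a|_0^2$. Since $0<\nu+2\om<2\om$, the first term of \eqref{solv} is at least
\[
\om^{-2}|q_a|_0^2=\om^{-2}k_{\ell_01}^2|h_a|_0^2,
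\]
and $k_{\ell_01}\to a_0>0$ as $\ell_0\to\infty$, uniformly on $\cI$. On the other hand, $K_1$ has a weakly singular kernel, so it is compact on $L^2(S)$ and norm continuous in $e$. Its norm on $\cY_{\ell_0}$ therefore tends to zero uniformly on $\cI$. This contradicts \eqref{solv} for large $\ell_0$.
\end{proof}

We let $\mathfrak D$ be the set of all eccentricities obtained from Lemmas \ref{lem:res} and \ref{lem:coupling} as $\cI$ varies. It is dense in $(e_J,e_R)$. For $e\in\mathfrak D$, choose $\alpha=(\kappa_1\kappa_2)^{-1/2}$ and $\beta=1/\kappa_1$. Then \eqref{PQ} says that
\be\label{ray}
\sP Q(V,V)=V,\qquad\beta\ne0 .
\ee

\subsection{Expansion to all orders}
Put $\tau:=-t$ and $\vt:=\log\tau$.

\begin{lemma}\label{lem:formal}
For $e\in\mathfrak D$ and large $\tau$, there are a smooth odd map $\eta_*$ and a smooth even function $\Pi_*$ with the following properties.
\begin{enumerate}[(i)]
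\item They differ from their values at the spheroid by $O(\tau^{-1})$, with all derivatives in $t$ and $y$.
\item The errors $R$, $j-1$ and $(\Pi_*-\Psi[\eta_*])|_S$ decay faster than any power of $\tau$, with all derivatives.
\item The $\cY_2$ component of $(A^{-1}\eta_*-y)\cdot y$ on $S$ is $2\tau^{-1}\operatorname{Re}\big(\beta\re^{-2i\nu t}(\vn\cdot y)^2\big)+o(\tau^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the component of $U$ with azimuthal number $m$ as $\re^{-im\nu t}$ times that of $\hat U$. Then $\hat U$ satisfies \eqref{formal} with $\cB$ in place of $\cL$. We seek $\hat U=\sum_{k\ge1}\tau^{-k}U_k(\vt)$, where $U_1=V$ and each $U_k$ is a polynomial with real coefficients in $\cP$. The equations are $V=\cB U_2+Q(V,V)$ and
\[
(k-\pa_\vt)U_k=\cB U_{k+1}+2Q(V,U_k)+F_k(U_1,\dots,U_{k-1}),\qquad k\ge2 .
\]
The first is solvable by \eqref{ray}, and it determines $(1-\sP)U_2$. Once $(1-\sP)U_k$ is known, the projection of the $k$-th equation reads
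\[
(k-\pa_\vt-\mathcal T)\,\sP U_k=\text{a known polynomial},\qquad\mathcal T:=2\sP Q(V,\cdot\,)|_{\ker\cB}.
\]
By \eqref{Green}, the range of $\mathcal T$ lies in $\operatorname{span}\{a,\bar a,b,\bar b\}$. So this is a finite-dimensional system with constant coefficients, and it has a polynomial solution. The rest of the $k$-th equation then determines $(1-\sP)U_{k+1}$. The same remark on the range of $\mathcal T$ shows that the axisymmetric part of $U_2$ does not depend on $\vt$.

Let $v=\sum\tau^{-k}v_k$ be the resulting velocity. We solve $\pt\zeta=v(t,\zeta)$ by a series $\zeta=y+\sum\tau^{-k}\zeta_k$, whose coefficients, like the $v_k$, are polynomials in $\re^{\pm i\nu t}$, $\vt$ and $y$. The equation of order $k$ is
\[
\pt\zeta_k+(k-1-\pa_\vt)\zeta_{k-1}=v_k+\zeta_{k-1}\cdot\nabla v_1+(\text{terms in }\zeta_1,\dots,\zeta_{k-2}),
\]
where $\zeta_0:=0$ and $\pt$ acts on the exponentials only. Since $v_1$ has zero mean in $t$, the mean of this equation determines the mean of $\zeta_{k-1}$. The remainder determines the oscillating part of $\zeta_k$. By the remark on $U_2$, the coefficient $\zeta_1$ does not depend on $\vt$.

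We verify \eqref{Lag} for $\eta=A\zeta$ and $\Pi(t,\zeta)$. Suppose that a series $f$ without a term of order zero satisfies $\pt f=gf$, where $g=\tau^{-1}g_1+\cdots$ and $g_1$ has zero mean. Its lowest coefficient $f_k$ would be independent of the exponentials and would satisfy $(k-\pa_\vt)f_k=0$. Hence $f=0$. This applies to $\det D\zeta-1$, with $g=0$. It also applies to $|\zeta|-\varrho(t,\zeta/|\zeta|)$ for $y\in S$. Indeed, the kinematic condition makes $(\pt+v\cdot\nabla)(|y|-\varrho)$ a multiple of $|y|-\varrho$, and the leading part of the factor is linear in $V$. So $j=1$, and $\zeta$ maps $S$ to the boundary. Truncations of high order of the two descriptions therefore give domains, and hence potentials, that agree to high order. This proves the last condition in \eqref{Lag}.

By Borel's lemma there are smooth $\eta_*,\Pi_*$ having these series as asymptotic expansions, with all derivatives. They satisfy (i) and (ii). Property (iii) holds because $\zeta_1\cdot y$ is the leading coefficient of $h$, and $h_a\in\cY_{\ell_0}$.
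\end{proof}

\section{\bf Uniform estimates and the exact solution}\label{sec:est}

We correct $(\eta_*,\Pi_*)$ by the Nash--Moser theorem in Lagrangian variables, as Lindblad \cite{Li} did on short time intervals. Let $t_1$ be very negative. Let $\cS^k$ be the space of $f\in C^k((-\infty,t_1];C^\infty(\bar B))$ for which all the norms
\[
\tn f_s:=\sum_{i\le k}\sup_t\big(\|\pt^if\|_s+\tau^s\|\pt^if\|_0\big)
\]
are finite. Vector fields are taken odd and scalars even. By interpolation,
\be\label{wt}
\sup_t\tau^r\|\pt^if\|_s\le C\tn f_{r+s}\qquad(i\le k).
\ee
Let $\chi$ be a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The dyadic decomposition defined by the operators $\chi(2^{-n}\Lambda)\chi(2^{-n}\tau)$ shows that $\cS^k$ is a tame Fr\'echet space in the sense of \cite{Ha}. So is the subspace $\cS^1_0$ of functions vanishing on $S$, since it is the range of the tame projection $f\mapsto f-\mathsf H(f|_S)$.

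For $(\tilde\eta,\tilde\Pi)\in\cS^3\times\cS^1_0$ put
\[
\eta:=\eta_*+\tilde\eta,\qquad\Pi:=\Pi_*+\tilde\Pi+\mathsf H\big((\Psi[\eta]-\Pi_*)|_S\big),\qquad
\cF(\tilde\eta,\tilde\Pi):=(R,\,j-1).
\]
The boundary condition in \eqref{Lag} holds by construction. Let $\fm_s:=1+\tn{(\tilde\eta,\tilde\Pi)}_{s+d}$. We work in the open set $\cU$ where $\tn{(\tilde\eta,\tilde\Pi)}_{d_0}<1$. Here $d_0$ is so large that $\fm_s$ is bounded on $\cU$ for the finitely many fixed values of $s$ used below. By Lemmas \ref{lem:formal}(ii) and \ref{lem:pot}(i), $\cF:\cU\to\cS^1\times\cS^3$ is a smooth tame map.

To invert its derivative, set $w=jW$ in \eqref{var} and multiply the first equation by $D\eta^T$. A prescribed divergence $g\in\cS^3$ is removed by subtracting $y\int_0^1g(ry)r^2dr$ from $w$. The boundary term so created is removed by subtracting its harmonic extension from $q$. These operations are tame, and we are left with
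\be\label{lin}
M_2\pt^2w+M_1\pt w+M_0w+\nabla q=f,\quad\dv w=0\ \text{ in }B,\qquad q=Kh,\quad h:=w\cdot y\ \text{ on }S .
\ee
Here $M_2=j^{-1}D\eta^TD\eta$ is symmetric. Each term of $M_0$ contains one of the rapidly decaying factors $\pt j$, $\pt^2j$, $\nabla R$. Hence Lemmas \ref{lem:formal} and \ref{lem:pot}(i) give, for $i=0,1$,
\be\label{coef}
\begin{gathered}
\|\pt^i(M_2-G_0)\|_s+\|\pt^i(M_1-2\om J)\|_s+\tau\|\pt^iM_0\|_s\le C_s\fm_s/\tau,\\
\big\|[Z_1,[\dots[Z_s,\pt^i(K-K_0)]\dots]]\big\|_{L^2\to L^2}\le C_s\fm_s/\tau,
\end{gathered}
\ee
where $Z_1,\dots,Z_s$ are any of the three infinitesimal rotations of $S$.

\begin{lemma}\label{lem:lin}
If $t_1$ is sufficiently negative, then at every point of $\cU$ and for every $f\in\cS^1$, problem \eqref{lin} has a unique solution $(w,q)\in\cS^3\times\cS^1$. There is $d'$ such that for all $s$,
\[
\tn w_s+\tn q_s\le C_s\big(\tn f_{s+d'}+\fm_s\tn f_{d'}\big).
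\]
\end{lemma}

\begin{proof}
Problem \eqref{lin} is equivalent to $\dv w=0$ and
\be\label{weak}
\int_B(M_2\pt^2w+M_1\pt w+M_0w)\cdot\psi+\int_S(Kh)\,\psi\cdot y=\int_Bf\cdot\psi
\ee
for all odd divergence-free $\psi$. We first restrict $w$ and $\psi$ to polynomials of degree at most $n$, where $n$ is large, and solve with zero data at $t=-n$. By Lemma \ref{lem:comm} this space of fields is invariant under $\Lambda$. The constants below do not depend on $n$. Put
\[
\cN_s:=\|\pt w\|_s+|h|_s+\tau^{-1}\|w\|_s ,
\]
and recall that $|\psi\cdot y|_{-1/2}\le C\|\psi\|_0$ when $\dv\psi=0$.

\emph{The basic energy.} In this step the right side of \eqref{weak} may be any linear functional of $\psi$, with $L^2$ norm $F(t)$. Let $P$ be the orthogonal projection onto the sum of the $\cP_{\ell m}$ with $\ell\le4$. By Lemma \ref{lem:modes}(i), its range carries a positive definite quadratic form $\mathcal Q$ that is invariant under $\re^{t\cL}$. The numbers $k_{\ell m}$ with $\ell\ge6$ have a positive lower bound. So after multiplying $\mathcal Q$ by a large constant, $\cE(U,U)+\mathcal Q(PU)$ is equivalent to $\|v\|_0^2+|h|_0^2$.

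Let $\tilde v$ be the divergence-free field of degree at most $3$ with $\int_B G_0\tilde v\cdot\psi=\int_B M_2\pt w\cdot\psi$ for all such fields $\psi$, and let $\tilde U=(\tilde v,Ph)$. By \eqref{coef} and \eqref{weak},
\[
|\tilde U-P(\pt w,h)|\le C\cN_0/\tau,\qquad|\pt\tilde U-\cL\tilde U|\le C(\cN_0/\tau+F).
\]
For very negative $t_1$, the quantity
\[
\fe^2:=\int_BM_2\pt w\cdot\pt w+\int_Sh\,Kh+\mathcal Q(\tilde U)+\tau^{-2}\|w\|_0^2
\]
is therefore equivalent to $\cN_0^2$. Taking $\psi=\pt w$ in \eqref{weak}, and using \eqref{coef} and the skew-symmetry of $J$, we obtain
\be\label{basic}
\pt\fe\le\gamma\,\fe/\tau+CF
\ee
with a constant $\gamma$ that is uniform on $\cU$.

\emph{The acceleration.} The choice $\psi=\pt^2w$ gives $\|\pt^2w\|_0\le C(\cN_1+\|f\|_0)$. For an integer $s\ge2$, the choice $\psi=\Lambda^{2s-2}\pt^2w$ and Lemma \ref{lem:comm} give
\[
\|\pt^2w\|_{s-1}\le C\big(\|[\Lambda^{s-1},M_2]\pt^2w\|_0+\|M_1\pt w+M_0w-f\|_{s-1}+|Kh|_{s-1/2}\big).
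\]
We estimate the commutator by \eqref{KP}, and note that $|Kh|_s\le C_s(|h|_s+\fm_s|h|_0)$ by \eqref{coef}. Interpolation then shows that for every $\delta>0$,
\be\label{acc}
\|\pt^2w\|_{s-1}\le\delta\cN_s+C_{s,\delta}\big(\|f\|_s+\fm_s(\cN_1+\|f\|_0)\big).
\ee

\emph{Higher norms.} Let $s\ge2$ be even. Replace $\psi$ by $\Lambda^s\psi$ in \eqref{weak}. By Lemma \ref{lem:comm}, $\Lambda^sw$ satisfies \eqref{weak} with a right side of norm
\[
F_s\le C\Big(\|f\|_s+\sum_{i=0}^2\|[\Lambda^s,M_i]\pt^iw\|_0+|[\Lambda^s,K]h|_{1/2}\Big).
\]
Since $\Lambda$ commutes with $G_0$, $J$ and $K_0$, every commutator here carries a factor $1/\tau$. On $S$, the operator $\Lambda^s$ is a polynomial in the infinitesimal rotations, so \eqref{coef} gives
\[
|[\Lambda^s,K]h|_r\le C_s\tau^{-1}\big(|h|_{s-1+r}+\fm_s|h|_0\big),\qquad r=0,1 .
\]
We interpolate to $r=\frac12$, and use \eqref{KP} and \eqref{acc} for the other commutators. For every $\delta>0$ this yields
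\[
F_s\le\delta\,\cN_s/\tau+C_{s,\delta}\big(\|f\|_s+\fm_s(\cN_1+\|f\|_0)/\tau\big).
\]
Let $\fe_s$ be the quantity $\fe$ formed from $\Lambda^sw$. Taking $\delta$ small in \eqref{basic}, we find
\[
\pt\fe_s\le(\gamma+1)\,\fe_s/\tau+C_s\big(\|f\|_s+\fm_s(\cN_{s'}+\|f\|_0)/\tau\big).
\]
Here $s'=2$ if $s\ge4$. If $s=2$ we can take $s'=0$, because $\fm_2$ is bounded and $\cN_1$ can be interpolated between $\cN_0$ and $\cN_2$. Notice that the growth exponent $\gamma+1$ does not depend on $s$. Multiply by $\tau^{\gamma+1}$ and integrate, treating $s=0$, $s=2$ and $s\ge4$ in turn. For all $r\ge\gamma+2$ we obtain
\be\label{unif}
\sup_t\tau^r\cN_s\le C_{r,s}\Big(\sup_t\tau^{r+1}\|f\|_s+\fm_s\sup_t\tau^{r+1}\|f\|_2\Big).
\ee

\emph{Conclusion.} The derivative $\pt^2w$ is bounded by \eqref{acc}, and $\pt^3w$ is bounded by the same argument applied to the time derivative of \eqref{weak}. Letting $n\to\infty$ along a subsequence gives a solution of \eqref{weak} with these bounds. It is $C^3$ in time, since $f$ and the coefficients are $C^1$. We recover $q$ from $\nabla q$ by radial integration, the constant being fixed by $q=Kh$.

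Now use \eqref{unif} twice, once with $r$ fixed and $s$ arbitrary, and once with $s$ fixed and $r$ arbitrary. Together with \eqref{wt}, this bounds the two parts of the norm $\tn{\cdot}_s$ as claimed. Finally, if $f=0$ then $\tau^\gamma\fe$ is nonincreasing by \eqref{basic} and vanishes at $t=-\infty$. This proves uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the following form of the Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha}. If a smooth tame map between tame Fr\'echet spaces has an invertible derivative at every point of an open set, and the family of inverses is continuous and tame, then the map is locally invertible there.

By Lemma \ref{lem:lin}, $D\cF$ is invertible on $\cU$ with tame bounds. Continuity of the inverses follows from these bounds and the resolvent identity. Hence the range of $\cF$ contains a neighbourhood of $\cF(0)$. As $n\to\infty$, the functions $\chi(\tau/n)\cF(0)$ converge to $\cF(0)$ in $\cS^1\times\cS^3$. So for some $n$ and some $(\tilde\eta,\tilde\Pi)\in\cU$ we have $\cF(\tilde\eta,\tilde\Pi)=\chi(\tau/n)\cF(0)$. This vanishes for $t\le t_0:=\min\{t_1,-2n\}$. For these times
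\[
\Omega(t)=\eta(t,B),\qquad u=\pt\eta\circ\eta^{-1},\qquad p=\Pi\circ\eta^{-1}-\Psi_{\Omega(t)}
\]
solve \eqref{Euler}. The upper bound in \eqref{main:est} follows from Lemma \ref{lem:formal}(i).

For the lower bound, consider the matrix $\int_{\Omega(t)}xx^Tdx$. The centre of mass is $0$ by symmetry. Up to $o(\tau^{-1})$, this matrix is affected only by the $\cY_2$ part of the normal displacement. By Lemma \ref{lem:formal}(iii) and $\beta\ne0$, it differs from its value at the spheroid by a horizontal traceless matrix of size comparable to $1/\tau$, plus $o(\tau^{-1})$. After decreasing $t_0$, its three eigenvalues are therefore separated by at least $1/(C\tau)$. The matrix of central second moments of a spheroid $\Omega'$ has a double eigenvalue. If the semi-axes of $\Omega'$ are at most $2$, the two matrices differ by at most $C|\Omega(t)\triangle\Omega'|$. Hence $\dev(\Omega(t))\ge1/(C\tau)$.
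\end{proof}

\section{\bf The potential of a deformed spheroid}\label{sec:pot}

This section uses only the definitions above and \S\ref{sub:leg}. We begin with the dependence of the potential on the shape.

\begin{lemma}\label{lem:pot}
\begin{enumerate}[(i)]
\item For $\|\eta-Ay\|_d$ small, $\Psi[\eta]|_S$ and $\pa_r\Psi[\eta]|_S$ are smooth tame functions of $\eta$, with respect to the norms $\|\cdot\|_s$ and $|\cdot|_s$. Let $\mathcal K_\eta$ be the operator on $S$ with kernel $|\eta(y)-\eta(y')|^{-1}$. The $s$-fold commutators of its variation $\delta\mathcal K_\eta$ with infinitesimal rotations have $L^2$ operator norm at most $C_s(\|\delta\eta\|_{s+d}+\|\eta\|_{s+d}\|\delta\eta\|_d)$.
\item The Taylor coefficients of $\Psi[\eta]|_S$ at $\eta=Ay$, evaluated on polynomial variations, are polynomials.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the Newtonian part needs discussion. It equals
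\[
-\int_B\frac{\det D\eta(y')}{|\eta(y)-\eta(y')|}\,dy' .
\]

(i) Rotating $y$ and $y'$ simultaneously, we see that an infinitesimal rotation $Z$ applied to this integral acts on the integrand as $Z_y+Z_{y'}$. The same is true of a commutator of $Z$ with $\mathcal K_\eta$. Differentiation of the denominator produces factors $Z^\alpha\eta(y)-Z^\alpha\eta(y')$, and each factor comes with one more negative power of $|\eta(y)-\eta(y')|$. This distance is comparable to $|y-y'|$. Since $Z$ lifts to a rotation of $\mathbb S^4$, each factor is bounded by $C_\alpha\|\eta\|_{|\alpha|+d}|y-y'|$. So the order of the singularity does not change.

Differentiation with respect to $\eta$ has the same effect, with $\delta\eta$ in the new factors. The singularities are $|y-y'|^{-1}$ or $|y-y'|^{-2}$ in $B$, and $|y-y'|^{-1}$ on $S$, and all are integrable. The bounds follow from interpolation of the products of norms and from Schur's test.

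(ii) Each coefficient is a finite sum of integrals $\int_BF(y,y'-y)|A(y'-y)|^{-2i-1}dy'$, where $F$ is a polynomial, homogeneous of some degree $k\ge2i$ in its second argument. We argue as in the classical computation of the attraction of an ellipsoid. For $y\in S$ put $y'=y+r\theta$ with $|\theta|=1$ and $0<r<-2y\cdot\theta$. The integral becomes
\[
\frac1{k-2i+2}\int_{y\cdot\theta<0}F(y,\theta)\,(-2y\cdot\theta)^{k-2i+2}\,|A\theta|^{-2i-1}\,d\theta .
\]
The integrand is even in $\theta$. So this is half the integral over the whole sphere, which is a polynomial in $y$.
\end{proof}

The numbers $k_{\ell m}$ are Poincar\'e's coefficients of stability \cite{Po}. The facts about them that we need are classical, and we include a short verification. Define polynomials $N_*$ and $N_{\ell m}$, for $0\le m\le\ell$, by
\[
N_*(z):=\frac{1-3z}2,\qquad N_{\ell m}(\mu^2):=\frac{(\ell-m)!}{(\ell+m)!}\,P_\ell^m(\mu)^2,
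\]
and let $I(N)=\int_0^1N(\mu^2)(\mu^2+\xi^2)^{-1}d\mu$ as in \eqref{kI}.

\begin{lemma}\label{lem:k}
\begin{enumerate}[(i)]
\item We have $a_0=4\pi\xi^2I(z)$, $\om^2=4\pi\xi^2I(N_*)$ and $K_0Y_\ell^{\pm m}=k_{\ell m}Y_\ell^{\pm m}$, where $k_{\ell m}=4\pi\xi^2I(z-N_{\ell m})$. In particular $0<a_0-k_{\ell m}\le4\pi/(2\ell+1)$.
\item Let $e<e_R$ and let $\ell\ge2$ be even. Then $k_{\ell m}>0$ unless $(\ell,m)$ is $(2,0)$, $(2,2)$ or $(4,4)$. Moreover $\om^2+4k_{44}>0$ and $2\om^2+3k_{20}>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the spheroidal coordinates $x_1+ix_2=e\sqrt{(1+\rho^2)(1-\mu^2)}\,\re^{i\varphi}$, $x_3=e\rho\mu$. The surface of the spheroid is $\rho=\xi$, and there $\mu=y_3$. Let $F(\rho):=|P_\ell^m(i\rho)|$. The interior and exterior harmonics are $F\,Y_\ell^m$ and $F\int_\rho^\infty\frac{d\rho'}{(1+\rho'^2)F(\rho')^2}\,Y_\ell^m$. Matching them across the surface shows that $c\,\mathcal K_{Ay}$ multiplies $Y_\ell^m$ by
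\be\label{slm}
s_{\ell m}=4\pi\xi\int_\xi^\infty\frac{F(\xi)^2}{F(\rho)^2}\,\frac{d\rho}{1+\rho^2}=4\pi\xi^2I(N_{\ell m}).
\ee
For the second equality, let $\Theta=P_\ell^{(m)}$. By orthogonality,
\[
\int_{-1}^1\frac{P_\ell^m(\mu)^2}{i\xi-\mu}\,d\mu=\Theta(i\xi)\int_{-1}^1\frac{\Theta(\mu)(1-\mu^2)^m}{i\xi-\mu}\,d\mu .
\]
The right side is a constant times the product of the Legendre functions of the first and second kind \cite[\S4.61]{Sz}. So the two expressions in \eqref{slm} are proportional, and both tend to $4\pi/(2\ell+1)$ as $\xi\to\infty$.

The divergence theorem now gives
\[
\nabla_y\big(\Psi_{AB}(Ay)\big)=\big((s_{11}-\om^2)y_1,\,(s_{11}-\om^2)y_2,\,s_{10}y_3\big)\qquad\text{on }S .
\]
So equilibrium means $\om^2=s_{11}-s_{10}$, which is \eqref{Mac}, and then $a_0=s_{10}$. Since $N_{10}=z$ and $N_{11}=\frac12(1-z)$, the formulas follow.

(ii) We have $\rho F'/F=\sum\rho^2/(\rho^2+\mu_i^2)$, where the $\mu_i$ are the zeros of $\Theta$ together with $m$ copies of $1$. By \eqref{slm}, increasing $F'/F$ decreases $s_{\ell m}$. If $\ell-m$ is odd, then $0$ is a zero of $\Theta$, so $s_{\ell m}<s_{10}$. If $\ell=m\ge6$, then $s_{\ell m}\le s_{66}$.

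If $\ell\ge4$ and $\ell-m$ is even and positive, then the differential equation for $\Theta$ at $\mu=0$ shows that the mean of $\mu_i^{-2}$ over its zeros is $\ell+m+1\ge5$. So two zeros satisfy $\mu_i^2\le\frac15$. The zeros of $P_3'$ have $\mu_i^2=\frac15$, and hence $s_{\ell m}\le s_{31}$.

It remains to show that $I(N)>0$ for
\[
z-N_{31},\qquad z-N_{66},\qquad N_*+4(z-N_{44}),\qquad 2N_*+3(z-N_{20})=1-\tfrac34(3z-1)^2 ,
\]
where $N_{31}=\frac3{16}(5z-1)^2(1-z)$, $N_{66}=\frac{231}{1024}(1-z)^6$ and $N_{44}=\frac{35}{128}(1-z)^4$. The last polynomial changes sign once on $[0,1]$, from positive to negative, and its integral in $\mu$ is $\frac25$. The weight $(z+\xi^2)^{-1}$ is decreasing, so $I(N)>0$.

Each of the first three changes sign once, from negative to positive. For $z-N_{31}$, this holds because it increases on $[0,\frac15]$ and $N_{31}\le\frac34z$ on $[\frac15,1]$. The other two are increasing. Since $e_R^2<\frac{10}{11}$, we have $\xi^2>\frac1{10}$, so the ratio $(z+\frac1{10})/(z+\xi^2)$ increases with $z$. It therefore suffices to treat $\xi^2=\frac1{10}$. There $I(1)=\sqrt{10}\arctan\sqrt{10}=3.99876\ldots$ and $I(z^{k+1})=\frac1{2k+1}-\frac1{10}I(z^k)$. To three decimals, this gives
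\[
I(z)=0.600,\quad I(N_{31})=0.496,\quad I(N_{66})=0.545,\quad I(N_{44})=0.731,\quad I(N_*)=1.099,
\]
and the three inequalities follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BO} H. J. Braviner and G. I. Ogilvie, Tidal interactions of a Maclaurin spheroid. I: Properties of free oscillation modes, arXiv:1404.2461.

\bibitem{Br} G. H. Bryan, The waves on a rotating liquid spheroid of finite ellipticity, \emph{Philos. Trans. Roy. Soc. London A} 180 (1889), 187--219.

\bibitem{Ch} S. Chandrasekhar, \emph{Ellipsoidal Figures of Equilibrium}, Yale University Press, 1969.

\bibitem{CS} B. Cheng and S. Schochet, Shallow water equations on a fast rotating surface, arXiv preprint, 2019.

\bibitem{Che} T. M. Cherry, Some examples of trajectories defined by differential equations of a generalised dynamical type, \emph{Trans. Cambridge Philos. Soc.} 23 (1925).

\bibitem{CV} Y. Colin de Verdi\`ere and J. Vidal, The spectrum of the Poincar\'e operator in an ellipsoid, arXiv:2305.01369.

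\bibitem{DX} C. F. Dunkl and Y. Xu, \emph{Orthogonal Polynomials of Several Variables}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Gr} H. P. Greenspan, On the non-linear interaction of inertial modes, \emph{J. Fluid Mech.} 36 (1969), 257--264.

\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem{Ho} J. B. Holt, The irreducibility of Legendre's polynomials, \emph{Proc. London Math. Soc.} (2) 11 (1913), 351--356.

\bibitem{Ke} R. R. Kerswell, Elliptical instability, \emph{Annu. Rev. Fluid Mech.} 34 (2002), 83--113.

\bibitem{KV} O. N. Kirillov and F. Verhulst, From rotating fluid masses and Ziegler's paradox to Pontryagin- and Krein spaces and bifurcation theory, arXiv:1907.04144.

\bibitem{KF} V. V. Kozlov and S. D. Furta, \emph{Asymptotic Solutions of Strongly Nonlinear Systems of Differential Equations}, Springer, 2013.

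\bibitem{La} J. Labarbe, On the stability of viscous Riemann ellipsoids, arXiv:2602.05658.

\bibitem{LL} N. R. Lebovitz and A. Lifschitz, New global instabilities of the Riemann ellipsoids, \emph{Astrophys. J.} 458 (1996), 699--713.

\bibitem{Li} H. Lindblad, Well-posedness for the motion of an incompressible liquid with free surface boundary, \emph{Ann. of Math.} 162 (2005), 109--194.

\bibitem{Ly} A. M. Lyapunov, Sur la stabilit\'e des figures ellipso\"\i dales d'\'equilibre d'un liquide anim\'e d'un mouvement de rotation, \emph{Ann. Fac. Sci. Toulouse} (2) 6 (1904), 5--116 (Russian original 1884).

\bibitem{Po} H. Poincar\'e, Sur l'\'equilibre d'une masse fluide anim\'ee d'un mouvement de rotation, \emph{Acta Math.} 7 (1885), 259--380.

\bibitem{Ri} B. Riemann, Ein Beitrag zu den Untersuchungen \"uber die Bewegung eines fl\"ussigen gleichartigen Ellipsoides, \emph{Abh. K\"onigl. Ges. Wiss. G\"ottingen} 9 (1860), 3--36.

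\bibitem{RS} P. H. Roberts and K. Stewartson, On the stability of a Maclaurin spheroid of small viscosity, \emph{Astrophys. J.} 137 (1963), 777--790.

\bibitem{RO} M. Rodr\'\i guez-Olmos and M. E. Sousa-Dias, Nonlinear stability of Riemann ellipsoids with symmetric configurations, arXiv:0712.3081.

\bibitem{So} V. A. Solonnikov, On instability of axially symmetric equilibrium figures of rotating viscous incompressible liquid, \emph{J. Math. Sci.} 136 (2006), 3812--3825.

\bibitem{Sz} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\end{thebibliography}

\end{document}
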